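# Syzygies of Veronese Embeddings up to a Bounded Shift of the Degree

Claude

*Autonomous unpublished manuscript*

**Abstract.** Ein and Lazarsfeld conjectured exactly where each row of the Betti table of the Veronese embedding $v_d(\mathbb P^n)$, and of the modules of the line bundles $\mathcal O(b)$ on it, begins and ends. We show that the conjecture holds after replacing $d$ by $d-c$, where $c$ depends only on $n$. The constant is the same for all rows, all degrees $d$, all twists $b$ and all ground fields. In particular $v_d(\mathbb P^n)$ has linear syzygies for $3(d-c)-3$ steps in every characteristic. In the last section we extend this to the Veronese re-embeddings of arbitrary projective schemes, possibly with nilpotents.

## 1 Introduction

The resolution of a rational normal curve is linear, and so is that of the double curves of Manolache [M], which he finds inside hyperplane sections of $v_d(\mathbb P^2)$. As he points out, much less is known about the Veronese varieties themselves. For $n\ge3$ one does not even know which of their Betti numbers are zero.

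Let $K_{p,q}(b;d)$ be the space of $p$-th syzygies of weight $q$ of $\mathcal O_{\mathbb P^n}(b)$ in the embedding $v_d$. Put $s_q(t)=\binom{t+q}{q}$ for $t\ge0$ and $s_q(t)=0$ for $t<0$. For $1\le q\le n$, $b\ge0$ and $d\ge b+q+1$ one has $K_{p,q}(b;d)\neq0$ when
$$s_q(d)-s_q(d-b-q-1)-q\ \le\ p\ \le\ s_n(d)-s_{n-q}(d)+s_{n-q}(b+q)-q-1 \tag{$*$}$$
(cf. [EL], [EEL]). Ein and Lazarsfeld conjectured that $K_{p,q}(b;d)=0$ for all other $p$. For $b=0$, $q=2$ the lower bound is $3d-2$, which gives the conjecture of Ottaviani and Paoletti [OP].

The case $q=n$ follows from Green's vanishing theorem, and the conjecture is known for $n\le2$. For general $n$, Green [G] proved that the first $d$ steps of the resolution are linear. Bruns, Conca and Römer [BCR] obtained $d+1$ steps under a restriction on the characteristic. Vu settled the conjecture of [OP] for $d=3,4$ in characteristic zero (cf. [V]).

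Two results are closest to ours. Park [P] proved, in any characteristic, that $K_{p,q}(b;d)=0$ for $q\ge 2$ and $p\le(d^{q-1}+bd^{q-2})/n!$. For fixed $b$ this has the right order of growth, the leading term in $(*)$ being $(b+q+1)d^{q-1}/(q-1)!$. Kemeny [K] gave, for $q=1$, an upper bound which agrees with $(*)$ in the two highest orders.

We prove that there is a constant $c=c(n)$ with the following property. Over any field, for $q,b,d$ as above and $d\ge c$, the group $K_{p,q}(b;d)$ can be nonzero only if
$$p\ \ge\ s_q(d-c)-s_q(d-c-b-q-1)-q$$
and, when $q<n$,
$$p\ \le\ s_n(d)-s_{n-q}(d-c)+s_{n-q}(b+q-c)-q-1$$
(**Theorem 2** and **Corollary 1**). So both ends of every row, each measured from the corresponding end of the resolution, are determined with relative error $O(1/d)$, uniformly in $b$. The result does not depend on the characteristic, although the Betti numbers do (cf. [A]). The conjecture itself would be the case $c=0$, which we do not prove.

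The proof lowers the degree one unit at a time along a hyperplane, in the spirit of the Horace method [H]. The hyperplane moves in the family introduced by Park [P], and this removes the cohomology supported on it. Each step leaves an elementary modification along the hyperplane, and discarding it at once would spoil the leading term. We therefore carry these modifications along until together they change the twist by one. For this reason we work with tensor products of exterior powers of several kernel bundles.

## 2 Preliminaries

We fix a field $\Bbbk$ and put $S=\Bbbk[X_0,\dots,X_n]$. For a graded $S$-module $\Gamma$, let $K_{p,q}(\Gamma;d)$ be the homology of
$$\Lambda^{p+1}S_d\otimes \Gamma_{(q-1)d}\to\Lambda^pS_d\otimes \Gamma_{qd}\to\Lambda^{p-1}S_d\otimes \Gamma_{(q+1)d}.$$
Thus $K_{p,q}(b;d)=K_{p,q}(S(b);d)$. Let $M_d=\ker(S_d\otimes\mathcal O\to\mathcal O(d))$. The exact sequences
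$$0\to\Lambda^{k+1}M_d\to\Lambda^{k+1}S_d\otimes\mathcal O\to(\Lambda^kM_d)(d)\to0\tag{1}$$
give the usual isomorphism
$$K_{p,q}(b;d)\cong H^q(\Lambda^{p+q}M_d(b))\qquad(1\le q\le n,\ b\ge-n).\tag{2}$$
Here and below, twists are applied after the exterior power. Reduction modulo $X_0^d,\dots,X_n^d$ leads to a Gorenstein ring with socle in degree $(n+1)(d-1)$ (cf. [EEL]). Hence $K_{p,q}(b;d)=0$ for $qd+b>(n+1)(d-1)$, and
$$K_{p,q}(b;d)^*\cong K_{s_n(d)-n-1-p,\ n-q}(d-n-1-b;d).\tag{3}$$

A *system* $A$ is a finite list of pairs $(d_i,k_i)$ of non-negative integers. The $d_i$ are its *degrees*. We write $\#A$ for the number of terms, $A+A'$ for concatenation, and
$$|A|=\sum k_i,\qquad\deg A=\sum d_i,\qquad E_A=\bigotimes\Lambda^{k_i}M_{d_i},\qquad P_A=E_A(\deg A).$$
The corresponding objects on $\mathbb P^{n-1}$ are $S'_d$, $M'_d$, $E'_A$, $P'_A$.

We recall Park's construction. Regard $\mathbb P^n$ as the space of effective divisors of degree $n$ on $\mathbb P^1$, and let $\mathcal H\subset Y=\mathbb P^n\times\mathbb P^1$ be the universal divisor. We write $(b)$ and $\langle m\rangle$ for twists coming from $\mathbb P^n$ and $\mathbb P^1$, and we omit pull-backs. Then
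$$\mathcal O(\mathcal H)=\mathcal O(1)\langle n\rangle,\qquad\mathcal H\cong\mathbb P^{n-1}\times\mathbb P^1,\qquad\mathcal O_{\mathcal H}(1)=\mathcal O(1)\boxtimes\mathcal O(1).$$
The fibres of $\mathcal H\to\mathbb P^1$ are hyperplanes. Put
$$V_d=S'_d\otimes\mathcal O_Y\langle d\rangle,\qquad N_d=\ker(V_d\to\mathcal O_{\mathcal H}(d)),\qquad\bar M_d=M'_d\boxtimes\mathcal O(d).$$
Restriction of forms gives $0\to S_{d-1}\otimes\mathcal O_Y\langle-n\rangle\to S_d\otimes\mathcal O_Y\to V_d\to0$. From it we obtain exact sequences of vector bundles on $Y$ and on $\mathcal H$:
$$0\to M_{d-1}\langle-n\rangle\to M_d\to N_d\to0,\tag{4}$$
$$0\to S_{d-1}\otimes\mathcal O_{\mathcal H}\langle-n\rangle\to M_d|_{\mathcal H}\to\bar M_d\to0.\tag{5}$$
In a local basis one sees that
$$\Lambda^jN_d=\ker\big(\Lambda^jV_d\to\Lambda^{j-1}\bar M_d(d)\big),\qquad\Lambda^jN_d\big/\Lambda^jV_d(-\mathcal H)=\Lambda^j\bar M_d,\tag{6}$$
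where $\Lambda^{-1}=0$. Define $\bar E_A$ and $\bar P_A$ on $\mathcal H$ using the bundles $\bar M_{d_i}$. Then
$$\bar E_A(b)\langle m\rangle=E'_A(b)\boxtimes\mathcal O\big(m+b+\textstyle\sum k_id_i\big).\tag{7}$$

The next two lemmas are versions, for several factors, of results of Green [G] and Park [P].

**Lemma 1.** *$H^q(E_A(b))=0$ for $q\ge1$ and $b\ge|A|-q$.*

Proof. We use induction on $n+\deg A$. The cases $n=0$ and $|A|=0$ are clear. As $M_0=0$, we may assume $k_1,d_1\ge1$. Restrict (4)–(6) to one fibre of $Y\to\mathbb P^1$.

By (4), $E_A$ is filtered by bundles $\Lambda^jN_{d_1}\otimes E_B$ with $|B|=|A|-j$ and $\deg B<\deg A$. For $j=0$ the induction applies directly. For $j\ge1$, by (5) and (6), this bundle is filtered by copies of $E_B(-1)$ and by bundles $E'_Z$ on the hyperplane with $|Z|\le|A|$ and $\deg Z\le\deg A+d_1$. Taking the induction first on $n$ and then on $\deg A$, it applies to all of them. ∎

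**Lemma 2.** *Let $q,e\ge1$, and let all degrees of $A$ be at least $\delta\ge1$. If $b\ge e-q-1$ and $|A|<e\delta^{q-1}/n^q$, then $H^q(E_A(b))=0$.*

Proof. We use induction on $n$. By Lemma 1 we may assume $2\le q\le n$. The direct image of $\mathcal O_{\mathcal H}(1)\langle-1\rangle$ on $\mathbb P^n$ is $\mathcal O^n$. So by (5) and (7) it suffices to prove that $H^q$ vanishes on the bundles $E'_B(b+1)\boxtimes\mathcal O(m)$ with
$$|B|\le|A|,\qquad m\ge b+\delta|B|-n(|A|-|B|).$$
By induction $H^q(E'_B(b+1))=0$. If $H^{q-1}(E'_B(b+1))\ne0$, the induction gives $|B|\ge e\delta^{q-2}/n^{q-1}$. Then $|B|\ge1$ and $\delta|B|>n|A|$, so $m>b+n\ge0$ and $H^1(\mathcal O(m))=0$. ∎

Once a lower bound $\delta\ge 1$ for the degrees is fixed, we say that a bundle on $\mathcal H$ has *type* $(k,b,m)$ if it is filtered by bundles $\bar E_B(b')\langle m'\rangle$ with $|B|\le k$, $b'\ge b$, $m'\ge m$. Types add under tensor products. By (5), $E_A|_{\mathcal H}$ has type $(|A|,0,-n|A|)$.

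**Lemma 3.** *Let $q,e\ge1$ and $T=e\delta^q/n^{q+1}$. If $F$ has type $(k,e-q-1,m)$ with $k<T$ and $q-m\le T$, then $H^{q+1}(F)=0$.*

Proof. Consider a piece $\bar E_B(b')\langle m'\rangle$. By Lemma 2, $H^{q+1}(E'_B(b'))=0$. If $H^q(E'_B(b'))\neq0$, the same lemma gives $\delta|B|\ge nT$. The degree on $\mathbb P^1$ in (7) is then at least $m-q+nT\ge0$. The Künneth formula finishes the proof. ∎

## 3 Lowering the degree along a moving hyperplane

For a system $R=((d_i,j_i))$ put
$$W_R=\bigotimes\Lambda^{j_i}V_{d_i},\qquad Q_R=\bigotimes\Lambda^{j_i-1}\bar M_{d_i}(d_i),$$
$$L_R=\ker(W_R|_{\mathcal H}\to Q_R),\qquad U_R=\ker(W_R\to Q_R)\otimes\mathcal O(\mathcal H).$$
The bundle $W_R$ is a direct sum of line bundles $\mathcal O\langle m\rangle$ with $m\ge0$. For the empty system, $U_R=W_R=\mathcal O_Y$ and $Q_R=\mathcal O_{\mathcal H}$. By (6), $U_{(d,j)}=\Lambda^jN_d(\mathcal H)$.

**Lemma 4.** *There are inclusions $W_R\subset U_R\subset W_R(\mathcal H)$ with quotients $L_R(\mathcal H)$ and $Q_R(\mathcal H)$. There is an inclusion $U_{R+R'}\subset U_R\otimes U_{R'}$ with quotient $L_R\otimes L_{R'}(2\mathcal H)$. The bundles $L_R$, $Q_R$ and $U_R|_{\mathcal H}$ have type $(|R|,0,0)$.*

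Proof. Let $y$ be a local equation of $\mathcal H$. Locally $W_R=L\oplus Q$ and $U_R=y^{-1}L\oplus Q$, where $L$ and $Q$ lift $L_R$ and $Q_R$. This gives the inclusions and their quotients.

Apply (1) on $\mathbb P^{n-1}$ to one factor after another. This filters $L_R$ by tensor products of some factors $\Lambda^{j_i-1}\bar M_{d_i}(d_i)$, one factor $\Lambda^{j_i}\bar M_{d_i}$, and the remaining factors $\Lambda^{j_i}V_{d_i}$. So $L_R$ has the stated type. The same is clear for $Q_R$, and $U_R|_{\mathcal H}$ is an extension of $L_R(\mathcal H)$ by $Q_R$. ∎

Put $U_R^0=U_R$ and $U_R^t=W_R(t\mathcal H)$ for $t\ge1$. Let $A=((d_i,k_i))$ have positive degrees. A *layer* of $A$ is a system $B=((d_i,j_i))$ with $0\le j_i\le k_i$. Its *residual* is $A_B=((d_i-1,k_i-j_i))$.

**Lemma 5.** *Let $G$ be a vector bundle on $Y$, and let $\tau:\{0,\dots,|A|\}\to\mathbb Z_{\ge0}$ satisfy $\tau(j)-1\le\tau(j+1)\le\tau(j)$. Suppose that the following hold for every layer $B$ of $A$, with $t=\tau(|B|)$ and $G_B=G\langle-n|A_B|\rangle$.*

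*(i) $H^q(Q_R\otimes\bar P_B\otimes G_B(\mathcal H))=0$ if $t\ge1$, and $H^q(W_R\otimes\bar P_B\otimes G_B(l\mathcal H))=0$ for $2\le l\le t$.*

*(ii) $H^{q+1}\big(U_R^t\otimes\bigotimes_iU_{(d_i,j_i)}\otimes P_{A_B}\otimes G_B\langle-n\#A\rangle\big)=0$.*

*Then $H^{q+1}(U_R\otimes P_A\otimes G)=0$.*

Proof. The bundle $\mathcal V=P_A\otimes G$ is locally generated by products involving $|A|$ sections of the bundles $M_{d_i}$. Let $\mathcal F^j$ be generated by the products in which all but at most $j$ of these sections lie in $M_{d_i-1}\langle-n\rangle$. Define $\mathcal G^j\supset\mathcal F^j$ in the same way, using the larger sheaves $\ker(M_{d_i}\to\bar M_{d_i})$. Inside the sheaf of rational sections of $W_R\otimes\mathcal V$ consider
$$\mathcal E=U_R\otimes\mathcal V\ \subset\ \mathcal E'=\sum_jU_R^{\tau(j)}\otimes\mathcal F^j\ \subset\ \mathcal E''=\sum_jU_R^{\tau(j)}\otimes\mathcal G^j.$$
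The $\mathcal F^j$ are subbundles and $\tau$ is non-increasing. So $\mathcal E'$ is filtered by the bundles $U_R^{\tau(j)}\otimes\mathcal F^j/\mathcal F^{j-1}$. By (4) these are direct sums of the bundles in (ii). Hence $H^{q+1}(\mathcal E')=0$.

Near a point of $\mathcal H$, lift a splitting of (5). This gives $\mathcal V=\bigoplus\mathcal V_i$, where $i$ counts the factors taken from the lifts of the bundles $\bar M$. Then $\mathcal G^j=\bigoplus y^{\max(0,i-j)}\mathcal V_i$. Since $yU_R^{t+1}\subset U_R^t$, the condition on $\tau$ gives
$$\mathcal E''=\bigoplus_iU_R^{\tau(i)}\otimes\mathcal V_i.$$
Replacing $\tau$ by $\min(\tau,l)$ for $l=0,1,\dots$ defines a global filtration from $\mathcal E$ to $\mathcal E''$. By the local description, its $l$-th quotient is $U_R^l/U_R^{l-1}$ tensored with the image of $\mathcal G^J$ in $\mathcal V|_{\mathcal H}$. Here $J$ is the largest index with $\tau(J)\ge l$. By (5) this image is filtered by copies of $\bar P_B\otimes G_B$ with $|B|\le J$.

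Thus (i) gives $H^q(\mathcal E''/\mathcal E)=0$. The map $H^{q+1}(\mathcal E)\to H^{q+1}(\mathcal E'')$ is therefore injective, and it factors through $H^{q+1}(\mathcal E')=0$. ∎

When the twist is small compared with the degree, no modification has to be carried to the next step.

**Lemma 6.** *There are $\varepsilon\in(0,\frac15]$ and $d_1$, depending only on $n$, with the following property. Let $2\le q\le n$, $d\ge d_1$, $1\le e\le\varepsilon d$ and $k\le e\,s_{q-1}(d)$. Let $J\le e\,s_{q-2}(d)$ be an integer such that*
$$H^{q-1}(\Lambda^jM'_d(e'-q))=0\quad\text{for all }j<J,\ e'\ge e.$$
*If $H^q(\Lambda^kM_d(e-q-1))\ne0$, then for some $0\le j\le k$ one has*
$$H^q(\Lambda^{k-j}M_{d-1}(e+t-q-1))\ne0,\qquad t=\max(0,J-j).$$

Proof. Put $b=e-q-1$. Apply Lemma 5 with $R$ empty, $A=(d,k)$, $G=\mathcal O(b-d)\langle-2\rangle$ and $\tau(j)=\max(0,J-j)$. Its conclusion fails by assumption.

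The bundles in (i) have the form $\Lambda^jM'_d(b+l)\boxtimes\mathcal O(\ast)$ with $j<J$ and $l\ge1$. The first factor has $H^{q-1}=0$ by hypothesis, and $H^q=0$ by Lemma 2 if $d_1$ is large. So (i) holds, and (ii) must fail for some $j$. This means that
$$H^{q+1}(\Lambda^jN_d\otimes F)\ne0,\qquad F=\Lambda^{k-j}M_{d-1}(b+t)\langle m\rangle,\quad m\ge-2-nk.$$
By (6), the cokernel of $\Lambda^jN_d\otimes F\to\Lambda^jV_d\otimes F$ has type $(k,\,d-q,\,-2-2nk)$, with $\delta=d-1$. Apply Lemma 3 with $q-1$ and $d$ in place of $q$ and $e$, so that $T=d(d-1)^{q-1}/n^q$. Since $k\le\varepsilon d\,s_{q-1}(d)$, the cokernel has $H^q=0$ when $\varepsilon$ is small and $d_1$ is large.

Hence $H^{q+1}(\Lambda^jV_d\otimes F)\neq0$, and so $H^q$ or $H^{q+1}$ of $\Lambda^{k-j}M_{d-1}(b+t)$ is nonzero. For large $d_1$, Lemma 2 excludes the second possibility. ∎

## 4 The vanishing theorem

Put $\sigma_q(a)=s_q(a)$ for $a\ge0$ and $\sigma_q(a)=a+1$ for $a<0$. Then
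$$\sigma_q(a)-\sigma_q(a-1)=\max(1,s_{q-1}(a)).\tag{8}$$
The *width* of a nonempty system $A$ is the difference between its largest degree and its smallest degree $\delta$. We call $A$ *$(q,\beta)$-narrow* if its width is at most $\min(4^{-q}\delta,\ \beta\#A)$.

**Theorem 1.** *Given $1\le q\le n$ and $\beta\ge1$, there is an integer $\eta\ge1$, independent of $\Bbbk$, with the following property. If $A$ is $(q,\beta)$-narrow, $a\in\mathbb Z$ and*
$$x(A):=\sum_i\big(s_q(d_i)-\eta\,s_{q-1}(d_i)-k_i\big)\ \ge\ \sigma_q(a),$$
*then $H^q(P_A(-a-q-1))=0$.*

Proof. For $q=1$ this is Lemma 1, with $\eta=1$. Let $q\ge2$. By induction the theorem holds for $(n-1,\,q-1,\,2\beta+2)$. Denote its constant by $\eta'$ and its function by $x'$.

We shall choose, in this order, a small $\lambda>0$, a large $\delta_0\ge d_1$ and a large $\eta\ge\eta'$. The letter $C$ stands for constants depending only on $n$. Put $u=\#A$ and $k=|A|$. We argue by induction on the smallest degree $\delta$ of $A$.

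*Step 1. Two initial cases.*

Let $\delta\le\delta_0$. For large $\eta$ we have $s_q(d_i)\le\eta\,s_{q-1}(d_i)$ for all $i$. The hypothesis then gives $k\le-a-1$, and Lemma 1 applies. From now on $\delta>\delta_0$.

Let $u=1$ and $e:=\delta-a\le\varepsilon\delta$. Then $a\ge0$ and $k<s_q(\delta)-s_q(a)$. Thus $e\ge1$ and $k\le e\,s_{q-1}(\delta)$. By the theorem on $\mathbb P^{n-1}$, Lemma 6 applies with
$$J=s_{q-1}(\delta)-\eta's_{q-2}(\delta)-s_{q-1}(a).$$
For $j$ and $t$ as in that lemma we have $j\ge J-t$, so
$$x((\delta-1,k-j))\ge s_q(a)-s_{q-1}(a)-t\ge\sigma_q(a-1-t).$$
By induction on $\delta$ all the groups in the conclusion of Lemma 6 vanish. This settles the case, and we exclude it from now on.

*Step 2. A schedule for lowering the degrees.*

Put $a^-=\max(0,-a)$. All degrees are at most $17\delta/16$. For large $\delta_0$ the hypothesis therefore gives
$$k\le Cu\delta^q+a^-,\qquad a\le1.1\,u^{1/q}\delta.\tag{9}$$
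Take $\lambda\le\min(4^{-q},\varepsilon/2)$ and $\ell=4\lfloor\lambda\delta/4\rfloor$. We may assume $\ell\ge\lambda\delta/2$. We shall make $\ell$ moves. In each move some terms are *active*, and their degrees drop by one.

- If $u\le8$, all terms are always active.
- If $u\ge9$, we group the moves in fours. At the start of a group, the terms whose degree is not maximal are divided into four classes of size at most $\lceil u/4\rceil\le u/3$. Each class is inactive in one of the four moves, a different one for each class.

Thus at least $2u/3$ terms are active in each move, the width never increases, and all degrees remain at least $0.9\delta$.

After the $\ell$ moves the system is again $(q,\beta)$-narrow. For $u\le8$ this holds because the width is at most $8\beta$ and $\delta_0$ is large. For $u\ge9$, a group of four moves lowers a positive width by $1$ and the smallest degree by $3$.

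Put $e_0=\lceil\varepsilon u\delta/2\rceil+a^-$. In every move
$$\text{(sum of the active degrees after the move)}-a\ \ge\ e_0.\tag{10}$$
For $a<0$ this is clear. For $a\ge0$ and $u=1$ it follows from $\delta-a>\varepsilon\delta$. For $u\ge2$ it follows from (9), because $0.9u-1.1\sqrt u\ge0.1u$ when $u\ge2$, and $0.6u-1.1\sqrt u\ge0.1u$ when $u\ge9$.

By (9), $k+u\le Ce_0\delta^{q-1}$. Put $T=e_0(0.9\delta)^q/n^{q+1}$. We can choose $\lambda$, and then $\delta_0$, so that $q+2+n(\ell+2)(k+u)\le T$. Taking $0.9\delta$ as the lower bound for the degrees, Lemma 3 gives
$$H^{q+1}(F)=0\quad\text{for all }F\text{ of type }\big(k+1,\ e_0-q-1,\ -2-n(\ell+2)(k+u)\big).\tag{11}$$

*Step 3. The sheaves occurring after $\nu$ moves.*

A *state at time $\nu$* is a quadruple $(R,D,\alpha,m)$ of the following kind. The system $D$ has $u$ terms, with the degrees reached after $\nu$ moves. The system $R$ lists, with their degrees before the move, the active terms of each of the last $w$ moves, for some $0\le w\le\nu$. The exponents in $R$ and $D$ and the integers $\alpha,m$ are subject to three conditions:

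(a) $|R|+|D|\le k$, $\ \alpha\le a$, $\ m\ge-2-\nu n(k+u)$;

(b) $0\le x'(R)\le s_{q-1}(\alpha+1)$;

(c) $x'(R)+x(D)-\sigma_q(\alpha)\ge\frac{\nu}{\ell}\,s_{q-1}(a+1)$.

We claim that for every state
$$H^{q+1}\big(U_R\otimes P_D(-\alpha-q-1)\langle m\rangle\big)=0.\tag{12}$$
The theorem is the case of the state $(\emptyset,A,a,-2)$ at time $0$. We prove the claim by descending induction on $\nu$.

Let $\nu=\ell$. By (a)–(c) we have $x(D)\ge\sigma_q(\alpha)$. So $H^q(P_D(-\alpha-q-1))=0$ by induction on $\delta$. Also $H^{q+1}(P_D(-\alpha-q-1))=0$, by Lemma 2 and (10). Hence (12) holds with $W_R$ in place of $U_R$. By Lemma 4 and (10), the quotient of the two sheaves is covered by (11). This proves (12).

Let $\nu<\ell$. Write $D=D_1+D_2$, where $D_1$ consists of the terms active in the next move. Put $X=x'(R)$ and $\kappa=s_{q-1}(\alpha)$. For a layer $B$ of $D_1$, the integer $x'(B)$ is a constant minus $|B|$. Define
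$$\tau(|B|)=\begin{cases}0&\text{if }x'(B)<\kappa-X,\\ 1&\text{if }\kappa-X\le x'(B)\le\kappa,\\ 1+x'(B)-\kappa&\text{if }x'(B)>\kappa.\end{cases}$$
As $X\ge0$, this function is allowed in Lemma 5. We apply that lemma to $R$, $D_1$ and $G=P_{D_2}(-\alpha-q-1)\langle m\rangle$. It remains to check its two conditions.

*Step 4. Condition (i).*

The nonzero bundles in (i) are direct sums of bundles $F\otimes P_{D_2}$, where
$$F=\bar P_Z(-\alpha'-q)\langle m'\rangle,\qquad\alpha'\le\alpha,\quad m'\ge m-nk.$$
In the second part of (i), $Z=B$. In the first part, $Z$ is $R+B$ with the exponents of $R$ lowered by one. In both cases the definition of $\tau$ gives
$$x'(Z)\ge\kappa\ge\max(0,\sigma_{q-1}(\alpha')).$$

The system $Z$ comes from $w'\le\ell$ consecutive moves. So $\#Z\ge2uw'/3$, and the width of $Z$ exceeds that of $A$ by at most $w'$. This width is therefore at most $\beta u+w'\le(2\beta+2)\#Z$. It is also at most $2\cdot4^{-q}\delta\le4^{1-q}\cdot0.9\delta$. Thus $Z$ is $(q-1,2\beta+2)$-narrow, and
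$$H^{q-1}(P'_Z(-\alpha'-q))=0.$$
From $x'(Z)\ge0$ we get $|Z|\le C\delta^{q-1}\#Z$. From (10) we get $\deg Z-\alpha'\ge\varepsilon\delta\,\#Z/2$. So for large $\delta_0$, Lemma 2 gives $H^q(P'_Z(-\alpha'-q))=0$ as well. By (7), $H^q(F)=0$.

By (1), $P_{D_2}$ is a quotient of a trivial bundle. The kernel $\mathcal K$ is filtered by bundles $E_{Z'}(b)$ with $|Z'|\le|D_2|+1$ and $b\ge0$. By (10) and (11), $H^{q+1}(F\otimes\mathcal K)=0$. Hence $H^q(F\otimes P_{D_2})=0$.

*Step 5. Condition (ii).*

Fix a layer $B$. Put $t=\tau(|B|)$, $D'=(D_1)_B+D_2$, $\alpha'=\alpha-t$ and
$$R'=\begin{cases}R+B&\text{if }t=0\text{ and }X+x'(B)\ge0,\\ B&\text{if }t=1\text{ and }x'(B)\ge0,\\ \emptyset&\text{otherwise.}\end{cases}$$
Use the inclusions $W\subset U$ and $U_{R_1+R_2}\subset U_{R_1}\otimes U_{R_2}$ of Lemma 4 repeatedly. They show that the bundle in (ii) contains a direct sum of bundles
$$U_{R'}\otimes P_{D'}(-\alpha'-q-1)\langle m'\rangle,\qquad m'\ge m-n(k+u).$$
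By Lemma 4 and (10), the successive quotients are bundles on $\mathcal H$ covered by (11). So it suffices to show that $(R',D',\alpha',m')$ is a state at time $\nu+1$.

Conditions (a) and (b) follow from the definitions. For (c), observe first that
$$x'(B)+x(D')=x(D)+(\eta-\eta')\sum_{\text{active}}s_{q-2}(d_i).\tag{13}$$
Next we have
$$X+x'(B)-x'(R')-\big(\sigma_q(\alpha)-\sigma_q(\alpha')\big)\ \le\ 2s_{q-2}(a+1)+1.\tag{14}$$
To see this, distinguish three cases.

- If $t=0$, the left side is at most $0$.
- If $t=1$, it is at most $s_{q-1}(\alpha+1)-s_{q-1}(\alpha)$, by (b) and (8).
- If $t\ge2$, then $x'(B)=\kappa+t-1$, and (8) gives $\sigma_q(\alpha)-\sigma_q(\alpha')\ge\kappa+s_{q-1}(\alpha-1)+t-2$. So the left side is at most $s_{q-1}(\alpha+1)-s_{q-1}(\alpha-1)+1$.

By (13) and (14), condition (c) holds at time $\nu+1$ as soon as
$$(\eta-\eta')\sum_{\text{active}}s_{q-2}(d_i)\ \ge\ 2s_{q-2}(a+1)+1+s_{q-1}(a+1)/\ell.$$
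The sum on the left is at least $u\delta^{q-2}/C$. By (9), the right side is at most $C\lambda^{-1}u\delta^{q-2}$. The choices of $\lambda$ and $\delta_0$ did not depend on $\eta$, so we can take $\eta$ large enough. ∎

For $e\ge1$ and $t\ge0$ put
$$h_q(e,t)=\sigma_q(t)-\sigma_q(t-e)=\sum_{i=0}^{e-1}\max(1,s_{q-1}(t-i)).$$
For $e\le t+1$ this is the Hilbert function, in degree $t$, of a hypersurface of degree $e$ in $\mathbb P^q$. The sum shows that $h_q(e,t)$ is non-decreasing in $q$ and $t$, strictly increasing in $e$, and at most $e\,s_{q-1}(t)$. It also shows that
$$h_q(e,t)\le h_q(e,t-1)+h_{q-1}(e,t)\qquad(q\ge2,\ t\ge1).\tag{15}$$

**Theorem 2.** *For every $n$ there is an integer $c=c(n)\ge0$ such that, over any field,*
$$H^q\big(\mathbb P^n,\Lambda^kM_d(e-q-1)\big)=0\quad\text{for }\ 1\le q\le n,\ \ d\ge c,\ \ e\ge1,\ \ k<h_q(e,d-c).$$

Proof. We use induction on $n$, and then on $d$. If $q=1$ or $d=c$, then $h_q(e,d-c)=e$ and Lemma 1 applies. So let $q\ge2$ and $d>c$. Let $\eta$ be a constant valid in Theorem 1 for $\beta=1$ and all $q\le n$. Take
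$$c\ge\max\big(c(n-1),\ d_1,\ 2^{n+2}\eta/\varepsilon\big).$$

Suppose $e\le\varepsilon d$. By induction on $n$, Lemma 6 applies with $J=h_{q-1}(e,d-c)$. For $j$ and $t$ as in that lemma, (15) gives
$$k-j\le k-J+t<h_q(e,d-1-c)+t\le h_q(e+t,d-1-c).$$
The result follows by induction on $d$.

Suppose $e>\varepsilon d$. Theorem 1, with $A=(d,k)$ and $a=d-e$, gives the vanishing for $k\le h_q(e,d)-\eta\,s_{q-1}(d)$. For $d/2\le t\le d$ we have
$$h_q(e,t)-h_q(e,t-1)=s_{q-1}(t)-\max(1,s_{q-1}(t-e))\ge\tfrac{\varepsilon}{2}s_{q-1}(t)\ge2^{-n-1}\varepsilon\,s_{q-1}(d).$$
Here we used that $s_{q-1}(t)/(t+1)$ is non-decreasing for $t\ge0$. At least $c/2$ of the integers $t$ with $d-c<t\le d$ satisfy $t\ge d/2$. Summing over them gives $h_q(e,d-c)\le h_q(e,d)-\eta\,s_{q-1}(d)$. ∎

**Corollary 1.** *Let $1\le q\le n$, $b\ge0$ and $d\ge\max(c,\,b+q+1)$. If $K_{p,q}(b;d)\ne0$, then*
$$p\ge s_q(d-c)-s_q(d-c-b-q-1)-q.$$
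*If moreover $q<n$, then*
$$p\le s_n(d)-s_{n-q}(d-c)+s_{n-q}(b+q-c)-q-1.$$

Proof. We have $h_q(e,t)\ge s_q(t)-s_q(t-e)$. The first inequality follows from (2) and Theorem 2 with $e=b+q+1$. For the second, apply (2) and Theorem 2 to the dual group in (3), which has weight $n-q$ and $e=d-b-q$. ∎

**Remark.** By (15), for $q\ge2$ the lower bound differs from that of $(*)$ by at most $c(b+q+1)s_{q-2}(d)$. The upper bound differs from that of $(*)$ by at most $c\,s_{n-q-1}(d)$. Both estimates remain valid when $b$ grows with $d$.

## 5 Linear syzygies coming from re-embeddings

The uniformity in the twist allows us to pass from $\mathbb P^n$ to any subscheme with the same constant $c$. The reduction by a free resolution is the one used by Raicu in the appendix of [R].

**Corollary 2.** *Let $X\subset\mathbb P^n$ be a closed subscheme with homogeneous ideal $I$, over any field. Let $d\ge\max(c+2,\operatorname{reg}I)$. Then*
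$$K_{p,q}(S/I;d)=0\quad\text{for }q\ge2\text{ and }p+q<h_q(q+1,d-c).$$
*In particular, the ideal of $v_d(X)$ in its linear span is generated by quadrics, and the resolution of its homogeneous coordinate ring is linear up to the step $3(d-c)-3$.*

Proof. Let $F_\bullet$ be the minimal free resolution of $S/I$. By the long exact sequences of Koszul cohomology, it suffices to show that $K_{p-i,q+i}(F_i;d)=0$ for all $i\ge0$.

For $i=0$ the group is $K_{p,q}(0;d)$. For $i\ge1$ the summands of $F_i$ are $S(-t)$ with $t\le d+i-1$, and
$$K_{p-i,q+i}(-t;d)=K_{p-i,q+i-1}(d-t;d).$$
So every group to be considered has the form $K_{p',q'}(e-q'-1;d)$ with $q'\ge q$, $e\ge q+1$ and $p'+q'\le p+q$. If $q'\le n$, it vanishes by (2) and Theorem 2. If $q'>n$, it vanishes because $q'd+e-q'-1>(n+1)(d-1)$.

For $t\ge2$ we have $h_q(q+1,t)\ge h_2(3,t)+q-2=3t+q-2$. Hence all syzygies of weight at least $2$ vanish for $p\le3(d-c)-3$. Finally, by [M, Lemma 1], the resolution in $\mathbb P^{s_n(d)-1}$ is the resolution in the linear span tensored with a Koszul complex of linear forms. ∎

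Since $K_{3d-2,2}(0;d)\neq0$ for $n\ge2$ and $d\ge3$, only the additive constant in this bound can be improved.

**Example.** Let the characteristic be zero, $V=S_1$, $d\ge c+2$ and $2\le t\le3(d-c)-1$. By Corollary 2, the Koszul complex of $v_d(\mathbb P^n)$ in total degree $t$ has homology only in weight one. So in the representation ring of $GL(V)$ we have the plethysm formula
$$K_{t-1,1}(0;d)=\sum_{i=0}^{t}(-1)^{i-1}\Lambda^{t-i}(S^dV)\cdot S^{id}V.$$

## References

[A] J. Andersen, *Determinantal rings associated with symmetric matrices: a counterexample*, Thesis, University of Minnesota, 1992.

[BCR] W. Bruns, A. Conca, T. Römer, *Koszul homology and syzygies of Veronese subalgebras*, Math. Ann. 351 (2011).

[EEL] L. Ein, D. Erman, R. Lazarsfeld, *A quick proof of nonvanishing for asymptotic syzygies*, Algebr. Geom. 3 (2016).

[EL] L. Ein, R. Lazarsfeld, *Asymptotic syzygies of algebraic varieties*, Invent. Math. 190 (2012).

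[G] M. Green, *Koszul cohomology and the geometry of projective varieties* I, II, J. Differential Geom. 19, 20 (1984).

[H] A. Hirschowitz, *La méthode d'Horace pour l'interpolation à plusieurs variables*, Manuscripta Math. 50 (1985).

[K] M. Kemeny, *Linear syzygies of projective space*, arXiv:2311.03625.

[M] N. Manolache, *Double rational normal curves with linear syzygies*, arXiv preprint, August 2000.

[OP] G. Ottaviani, R. Paoletti, *Syzygies of Veronese embeddings*, Compositio Math. 125 (2001).

[P] J. Park, *Asymptotic vanishing of syzygies of algebraic varieties*, Comm. Amer. Math. Soc. 2 (2022), 133–148.

[R] C. Raicu, *Representation stability for syzygies of line bundles on Segre–Veronese varieties*, arXiv:1209.1183.

[V] T. Vu, *Fourth Veronese embeddings of projective spaces*, arXiv:2612.47758.
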